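\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\def\cf{\hbox{\it cf.\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Systolic area via thin annuli]{Systolic area of abelian groups
and free products via thin annuli}
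\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the systolic area of every finitely generated abelian
group up to a universal factor. It has order $n^2/(\log n)^2$ for
$\Z^n$ and order $\log n/(\log\log n)^2$ for $\Z/n\Z$. The latter
solves, up to a constant, a problem of Rudyak and Sabourau.
We also show that the systolic area of every finitely presentable group
is at most $C\kappa/\log\kappa$, where $\kappa$ is its simplicial
complexity. In particular, the systolic area of the free product of $k$
copies of any group is sublinear in $k$, which answers a question of
Babenko, Balacheff and Bulteau.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All groups in this article are finitely presentable and all complexes
are finite. The letters $c$ and $C$ stand for positive universal
constants, which may change from one occurrence to the next. We write
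$f\asymp g$ if $cg\le f\le Cg$.

Let $X$ be a connected simplicial $2$-complex with a piecewise flat
metric. Its systole $\sys(X)$ is the infimum of the lengths of its
noncontractible loops. Following M.~Gromov \cite[p.~337]{Gr2}, the
\emph{systolic area} of a group $G$ is
\begin{equation}
\sigma(G)=\inf_{\pi_1(X)\simeq G}\ \frac{\area(X)}{\sys(X)^2},
\end{equation}
and its \emph{systolic ratio} is $\SR(G)=\sigma(G)^{-1}$. The
\emph{simplicial complexity} $\kappa(G)$ is the least number of
triangles in a simplicial $2$-complex with fundamental group $G$,
\cf\cite{BBB}.

\medskip
We are interested in the order of magnitude of $\sigma(G)$. We begin
with a summary of earlier work.

The systolic area vanishes on free groups and is bounded away from zero
on all other groups, \cf\cite{Gr1,KRS}. Yu.~Rudyak and S.~Sabourau
\cite{RS} showed that a bound on $\sigma(G)$ leaves finitely many
possibilities for $G$, provided that $G$ has \emph{zero Grushko free
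index}, that is, no free factor isomorphic to $\Z$. They deduced that
$\sigma(\Z/n\Z)$ tends to infinity with $n$, and proposed the problem
of evaluating it. They also showed that, for unfree $G$, the systolic
area of the free product $G^{*k}$ of $k$ copies of $G$ tends to
infinity with $k$, and they asked when $\sigma$ is additive under free
products.

I.~Babenko, F.~Balacheff and G.~Bulteau \cite{BBB} proved that
\begin{equation}\label{eq:linear}
\sigma(G)\le\frac{\kappa(G)}{2\pi},
\end{equation}
and that $\sigma(G)\ge\kappa(G)^{1-o(1)}$ for groups of zero Grushko
free index. For cyclic groups, they obtained
\begin{equation}\label{eq:oldcyclic}
(\log n)^{1-o(1)}\le\sigma(\Z/n\Z)\le C\log n .
\end{equation}
They showed that $\kappa(G^{*k})$ grows linearly in $k$ for every
unfree group $G$, and left open the corresponding question for
$\sigma(G^{*k})$. See \cite{Ba} for a recent survey.

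The order of $\sigma$ is known for surface groups. It is
$g/(\log g)^2$ in genus $g$, by the arithmetic examples of P.~Buser and
P.~Sarnak \cite{BS} and the lower bound of \cite{BPS}, which extends
the one of \cite{Gr1}. In such constructions the space comes first,
and the group is whatever it turns out to be. The difficulty addressed
here is to improve on \eqref{eq:linear} for a group given in advance.

\medskip
Our first result determines the systolic area of all abelian groups.

\begin{theorem}\label{theo:abelian}
Let $A$ be a finitely generated abelian group other than $0$ and $\Z$.
Let $r$ be its minimal number of generators and set
$N=r^2+\log|\Tors A|$. Then
\[
\sigma(A)\asymp\frac{N}{(\log N)^2}.
\]
In particular, for $n\ge3$,
\[
\SR(\Z/n\Z)\asymp\frac{(\log\log n)^2}{\log n}
\qquad\text{and}\qquad
\SR(\Z^n)\asymp\frac{(\log n)^2}{n^2}.
\]
\end{theorem}

Our second result shows that there is no sequence of groups of unbounded
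complexity for which \eqref{eq:linear} gives the right order.

\begin{theorem}\label{theo:universal}
Every unfree group $G$ satisfies
\begin{equation}\label{eq:universal}
\sigma(G)\le C\,\frac{\kappa(G)}{\log\kappa(G)}.
\end{equation}
\end{theorem}

It follows that $\sigma(G^{*k})/k$ always tends to zero. This answers
the question of \cite{BBB}, and shows that additivity fails by an
unbounded factor.

\begin{theorem}\label{theo:free}
For every unfree group $G$ and every $k\ge3$,
\[
\sigma(G^{*k})\le C\,\kappa(G)\,\frac{k}{\log k}.
\]
If, moreover, $G$ is finite or is the fundamental group of a closed
surface, then there is $c_G>0$ such that
\[
\sigma(G^{*k})\ge c_G\,\frac{k\log\log k}{(\log k)^2}.
\]
\end{theorem}

By the last inequality, the logarithm in \eqref{eq:universal} cannot be
replaced by its square, although it can for abelian groups and for
surface groups. We do not know the exact order of $\sigma(G^{*k})$,
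nor whether \eqref{eq:universal} is optimal.

\medskip
The upper bounds rest on two ideas. Normalize the systole to be $L$.
A disk which kills a relator of length $L$ ordinarily has area $L^2$.
Instead, we join relators lying far from each other by annuli of width
one, and attach a single disk to each long chain of annuli. When $L$ is
a small multiple of the logarithm of the number of relators, this
reduces the price of a relator to $L$. The closest precedent is the
bound $k/\log k$ of I.~Babenko and F.~Balacheff \cite{BB} on the
systolic volume of the $k$-th multiple of a homology class, obtained by
gluing along graphs of large girth. That result concerns dimensions at
least three, where $2$-cells have no volume.

For cyclic groups, one more factor of $L$ has to be saved. We construct
a complex which costs as much as $m$ relators, but realizes an integer
matrix with determinant $e^{cmL}$. We then expand $n$ in a number
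system whose base is this matrix.

\medskip
Here is the plan of the article. Section~\ref{sec:prelim} sets up a
combinatorial framework. The construction with annuli is carried out in
Section~\ref{sec:annuli} and translated into the language of
presentations in Section~\ref{sec:pres}. The complexes with large
determinant are built in Section~\ref{sec:block} and used in
Section~\ref{sec:integers}. Section~\ref{sec:lower} contains the lower
bounds. The three theorems are proved in Section~\ref{sec:main}. Two
lemmas on matrices are postponed to the Appendix.

\section{Combinatorial preliminaries}\label{sec:prelim}

By a \emph{cell complex} we mean a finite graph, possibly disconnected
and with loops or multiple edges, together with finitely many $2$-cells
attached along closed edge paths. In a cell complex, paths are edge
paths, every edge has length one, and distances are measured in the
$1$-skeleton. The letter $L$ always denotes a positive integer.

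\begin{definition}
The \emph{weight} $w(Z)$ of a cell complex $Z$ is the sum of the
squares of the perimeters of its $2$-cells. We say that $Z$ is
\emph{$L$-large} if every closed path of length less than $L$ is
contractible in $Z$.
\end{definition}

\begin{lemma}\label{lem:metric}
If $Z$ is connected and $L$-large, then
$\sigma(\pi_1(Z))\le 2w(Z)/L^2$.
\end{lemma}

\begin{proof}
We may assume that $\pi_1(Z)$ is unfree. Realize a cell of perimeter
$p$ as a flat cylinder of circumference and height $p$, closed at the
top by three equilateral triangles of side $p/3$. Its area is at most
$2p^2$.

An arc in this disk with ends on the boundary is at least as long as
some boundary arc with the same ends. Indeed, either it stays in the
cylinder and can be projected to the boundary, or its length is at
least $2p$. Hence every piecewise linear loop is freely homotopic to a
closed edge path of no greater length, and the systole is at least $L$.
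A subdivision makes the complex simplicial.
\end{proof}

We will also use a quantitative form of the residual finiteness of free
groups. The root counting argument is standard, \cf\cite{GHSSV}.

\begin{lemma}\label{lem:quotient}
Let $W$ be a set of nontrivial elements, of total length at most $n$,
in a free group $F$ of rank at most $10^5$. Then $F$ has a quotient of
order at most $Cn^3$ in which every element of $W$ is nontrivial.
\end{lemma}

\begin{proof}
Embedding $F$ in a free group of rank two multiplies lengths by a
bounded factor. So we may assume that $F$ is free on $x,y$. Take a
prime $p$ with $n<p\le2n$ and, for $\xi\in\F_p$, let
\[
x\mapsto\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad
y\mapsto\begin{pmatrix}1&0\\ \xi&1\end{pmatrix}.
\]
Write an element of $W$ as an alternating product of $j$ nontrivial
powers of $x$ and $y$. The exponents are nonzero modulo $p$. Its image
is therefore a matrix polynomial in $\xi$ of degree exactly $j$, and it
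equals the identity for at most $j$ values of $\xi$. In all, at most
$n<p$ values of $\xi$ are excluded.
\end{proof}

\section{Killing loops with thin annuli}\label{sec:annuli}

If $\Lambda$ is a subgraph of $Z$, connected or not, then $Z/\Lambda$
denotes the space obtained by collapsing all of $\Lambda$ to one point.
The greedy procedure below is modeled on the construction of graphs of
large girth by P.~Erd\H{o}s and H.~Sachs \cite{ES}.

\begin{proposition}\label{prop:annuli}
Let $Z$ be a cell complex and let $\Lambda$ be a nonempty subgraph with
at most $n$ edges such that $Z/\Lambda$ is connected. Let
$\gamma_1,\dots,\gamma_n$ be simple closed paths of length at most
$8L$, each starting at a vertex of $\Lambda$. Assume that every vertex
has degree at most $10^6$ and lies on at most $10^6$ of the $\gamma_i$.
Assume also that
\begin{enumerate}
\item[(a)] every closed path of length less than $L$ is contractible in
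$Z/\Lambda$;
\item[(b)] every path of length less than $L$ between two vertices of
the same $\gamma_i$ is homotopic in $Z/\Lambda$, with fixed ends, to an
arc of $\gamma_i$ which joins the same vertices and is not longer.
\end{enumerate}
Then
$G=\pi_1(Z/\Lambda)/\langle\!\langle\gamma_1,\dots,\gamma_n\rangle\!\rangle$
is the fundamental group of a connected $L$-large cell complex of
weight at most
\[
w(Z)+CnL+e^{CL}.
\]
\end{proposition}

\begin{proof}
We enlarge $Z$ step by step, while arranging the curves $\gamma_i$ into
disjoint linear chains. Initially, each curve is a chain by itself.

Let $Z'$ be the current complex. Suppose that $\gamma_i$ and $\gamma_j$
are ends of two different chains, have the same length $\ell$, and are
at distance at least $5L$ in $Z'$. Attach an annulus made of $\ell$
squares, whose transverse edges, called \emph{rungs}, join
$\gamma_i(s)$ to $\gamma_j(s)$ for $s\in\Z/\ell\Z$. Call the new
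complex $Z''$ and concatenate the two chains. The rung with $s=0$ has
both ends in $\Lambda$; we call it the \emph{base rung}.

\medskip
We claim that (a) and (b) pass from $Z'$ to $Z''$. Let $\beta$ be a
path in $Z''$ of length less than $L$ which is either closed or has
both ends on some $\gamma_h$. Suppose that $\beta$ crosses new rungs at
least twice. The part of $\beta$ between two consecutive crossings is a
path in $Z'$ which is too short to join $\gamma_i$ to $\gamma_j$. So
its ends lie on the same curve, say $\gamma_j$. By (b), we can replace
it by an arc of $\gamma_j$ which is not longer. We then push this arc
across the annulus to $\gamma_i$. This removes two crossings, shortens
$\beta$, and preserves its ends and its homotopy class in
$Z''/\Lambda$.

We may thus assume that there is at most one crossing. If there is
exactly one, then the rest of $\beta$, completed if necessary by an arc
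of $\gamma_h$ of length at most $4L$, joins $\gamma_i$ to $\gamma_j$ in
$Z'$ and has length less than $5L$. This is impossible. So $\beta$ lies
in $Z'$, and the claim follows.

\medskip
Repeat this step as long as possible, and let $Z_\infty$ be the final
complex. Fewer than $n$ annuli have been attached, and at most two to
each curve. Hence the degrees in $Z_\infty$ are at most $3\cdot10^6$.
It follows that at most $e^{CL}$ curves pass within distance $5L$ of a
given one. Choose one end of each chain. Since the process has stopped,
any two chosen curves of equal length are at distance less than $5L$.
There are at most $8L$ possible lengths, so the number of chains is at
most $e^{CL}$.

Let $\Lambda'$ be the union of $\Lambda$ and the base rungs. Form $X$
from $Z_\infty$ by attaching a $2$-cell along each chosen curve, and by
attaching the cone
\[
(\Lambda'\times[0,L])/(\Lambda'\times\{L\}),
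\]
divided into $L$ layers of squares and triangles, along
$\Lambda'\times\{0\}$. The annuli and the cone have total weight at
most $CnL$. The cells attached along the chosen curves have total
weight at most $64L^2e^{CL}$. This gives the bound on $w(X)$.

Collapsing the cone does not change the homotopy type of $X$. It turns
$Z$ into $Z/\Lambda$, and each annulus into a disk attached along
$\gamma_i\gamma_j^{-1}$. So the curves of a chain become equal in the
fundamental group, and one of them is killed. Hence
$\pi_1(X)\simeq G$.

Finally, consider a closed path in $X$ of length less than $L$. If it
passes through the apex, it stays in the cone and is contractible.
Otherwise, projecting the cone minus its apex to $\Lambda'$ deforms it
into a closed path in $Z_\infty$ which is not longer. By (a), this path
is contractible in $Z_\infty/\Lambda$. Hence it is contractible in the
union of $Z_\infty$ with the cone over $\Lambda$, which lies in $X$.
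\end{proof}

\section{Presentations at a given scale}\label{sec:pres}

We need presentations in which some relations are already realized by
an efficient complex, while the others are given by words.

\begin{definition}\label{def:pres}
An \emph{$L$-presentation} consists of
\begin{itemize}
\item a nonempty $2L$-large cell complex $Y$ with degrees at most
$10^5$;
\item a finite family of nonconstant shortest paths in $Y$ of length at
most $L$, called \emph{letters}, such that every component of $Y$
contains a letter and every vertex lies on at most $10^5$ letters;
\item a finite set $\mathcal R$ of words in the letters and their
inverses, called \emph{relators}.
\end{itemize}
Let $Y_*$ be obtained from $Y$ by identifying all the endpoints of all
the letters to one base point. The group presented is
$\pi_1(Y_*)/\langle\!\langle\mathcal R\rangle\!\rangle$. The
\emph{cost} of the presentation is
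\[
w(Y)+L\,|\mathcal R|,
\]
where $|\mathcal R|$ is the sum of the word lengths of the relators.
\end{definition}

An ordinary presentation is the special case where $Y$ is a disjoint
union of edges, each of which is a letter. In general, adding an
isolated edge to $Y$ adds a free generator at no cost. The disjoint
union of two $L$-presentations presents the free product of the two
groups.

\begin{theorem}\label{theo:cost}
If $G$ has an $L$-presentation of cost at most $P$, then
\[
\sigma(G)\le C\,\frac{P+e^{CL}}{L^2}.
\]
\end{theorem}

\begin{proof}
Using new generators, cut the relators into relators of length at most
three. Next, if a letter $x$ occurs $j>3$ times, replace its
occurrences by new generators $x_1,\dots,x_j$ and add the relators
$xx_1^{-1},x_1x_2^{-1},\dots,x_{j-1}x_j^{-1}$. Each of the two
operations multiplies $|\mathcal R|$ by at most three. So we may assume
that every relator has length one, two or three, and that every letter
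occurs at most three times.

Join each endpoint $v$ of a letter to a new vertex $o$ by an arc
$\lambda_v$, called a \emph{leg}, oriented away from $o$. The result is
homotopy equivalent to $Y_*$. Consider a relator $x_1\cdots x_j$, where
$x_i$ is a letter or its inverse and runs from $u_i$ to $v_i$. Attach a
disk along $\prod_i\lambda_{u_i}x_i\lambda_{v_i}^{-1}$. Doing this for
all relators, we get a space with fundamental group $G$.

Divide each disk into $2j$ sectors by \emph{spokes} issuing from its
center: one spoke to each of the $j$ boundary points mapped to $o$, and
one to the end $v_i$ of each $x_i$. The boundary of a sector passes
through $o$ once. It consists of a leg, two spokes and at most one
letter. Subdivide each leg and each spoke into $2L$ edges, and call
them \emph{long arcs}.

Now remove the open sectors, and separate the long arcs at $o$, giving
each of them its own endpoint. For each sector, join by an edge the two
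new endpoints which belong to its boundary. The new endpoints and these
edges form a graph $\Lambda$. Let $Z$ be the cell complex formed of
$Y$, $\Lambda$, the centers and the long arcs. The sectors give
$n=2|\mathcal R|$ simple closed paths $\gamma_1,\dots,\gamma_n$ of
length at most $7L+1$, which we base on $\Lambda$. By construction,
\[
G\simeq\pi_1(Z/\Lambda)/
\langle\!\langle\gamma_1,\dots,\gamma_n\rangle\!\rangle .
\]
The graph $\Lambda$ has $n$ edges. Every vertex of $Z$ has degree at
most $10^6$ and lies on at most $10^6$ curves. Let us check conditions
(a) and (b) of Proposition~\ref{prop:annuli}. By a \emph{piece} we mean
a center, or a component of $Y$ or of $\Lambda$.

A cyclically reduced closed path which enters a long arc has to cross
it. So, if its length is less than $2L$, it lies in a piece. Since $Y$
is $2L$-large, we obtain that
\begin{equation}\label{eq:2L}
\text{closed paths of length less than $2L$ are contractible in
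$Z/\Lambda$.}
\end{equation}
In particular, (a) holds.

Let $\beta$ be a path of length less than $L$ between two vertices of
$\gamma_i$, and let $\beta'$ be a shortest path with the same ends. If
$\beta'$ meets no piece, it lies in a long arc of $\gamma_i$.
Otherwise, it consists of a path in a single piece $\Pi$, possibly
preceded and followed by parts of long arcs of $\gamma_i$. The
intersection $\gamma_i\cap\Pi$ is a vertex, an edge with distinct ends,
or a letter. In each case it is a shortest path in $\Pi$, so the middle
part of $\beta'$ can be replaced by a subpath of it. Thus $\gamma_i$
contains an arc with the same ends as $\beta$ and of no greater length.
This arc is homotopic to $\beta$ in $Z/\Lambda$ by \eqref{eq:2L}. This
proves (b).

As $w(Z)=w(Y)$, the theorem follows from
Proposition~\ref{prop:annuli} and Lemma~\ref{lem:metric}.
\end{proof}

\section{Blocks with large determinant}\label{sec:block}

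By Hadamard's inequality, ordinary relators of total length $m$, which
cost $mL$, only produce determinants of size $e^{Cm}$. The next result
produces a determinant $e^{cmL}$ at comparable cost.

\begin{proposition}\label{prop:block}
Let $L\ge1000$. There are integers $k,m$, with $2\le k\le m$ and
$10^4\le m\le e^{CL}$, and an $L$-presentation of cost at most $CmL$,
with distinguished letters $x_1,\dots,x_k$ and $y_1,\dots,y_k$, such
that
\begin{enumerate}
\item[(i)] the group presented is free with basis $x_1,\dots,x_k$;
\item[(ii)] if $B_{il}$ is the exponent sum of $x_l$ in $y_i$, then the
matrix $B$ is nonnegative, its row and column sums are at most $m$, and
\[
|\det B|\ge e^{cmL}.
\]
\end{enumerate}
\end{proposition}

We call this presentation the \emph{block}, the $x_i$ its \emph{inputs}
and the $y_i$ its \emph{outputs}.

\begin{proof}
Set $d=10^4+1$ and $t=\lfloor L/250\rfloor\ge4$. In the free group $F$
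on $a,b_1,\dots,b_d$, define
\[
a_0=a,\qquad a_{s+1}=b_1a_sb_2a_s\cdots b_da_s,\qquad
u_{s,i}=b_1a_s\cdots b_{i-1}a_sb_i .
\]
The length of $a_s$ is at most $(2d)^s$. The elements
$a_s,b_1,\dots,b_d$ are linearly independent in the abelianization, so
they generate a free group of rank $d+1$. This group is also generated
by $a_s,u_{s,1},\dots,u_{s,d}$. Hence, for each $s$, the elements
$u_{s,1},\dots,u_{s,d}$ satisfy no nontrivial relation.

\medskip
\emph{The complex.}
Let $Y_0$ be the following mapping telescope. Its vertices are
$0,\dots,t$. There are loops $a^{(s)},b_1^{(s)},\dots,b_d^{(s)}$ at the
vertex $s$. For $s<t$, there is an edge $e_s$ from $s$ to $s+1$, and
there are $2$-cells expressing that
\[
e_sb_i^{(s+1)}e_s^{-1}=b_i^{(s)},\qquad
e_sa^{(s+1)}e_s^{-1}=b_1^{(s)}a^{(s)}\cdots b_d^{(s)}a^{(s)} .
\]
Labeling $a^{(s)},b_i^{(s)},e_s$ by $a_s,b_i,1$ identifies
$\pi_1(Y_0)$ with $F$.

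Let $W\subset F$ consist of the nontrivial labels of the closed paths
of length less than $2L$ in $Y_0$ and, for each $s<t$, of the
nontrivial reduced words of length at most $4L$ in
$u_{s,1},\dots,u_{s,d}$. There are at most $e^{CL}$ such elements, each
of length at most $e^{CL}$. By Lemma~\ref{lem:quotient}, they remain
nontrivial in a quotient $Q$ of $F$ of order $m\le e^{CL}$. The
positive words of length $t$ in the $u_{0,i}$ are distinct in $Q$, so
$m\ge d^t$.

Let $Y$ be the corresponding cover of $Y_0$, with vertices
$(g,s)\in Q\times\{0,\dots,t\}$. We call $s$ the level. The complex $Y$
is $2L$-large, its degrees are at most $2d+4$, and $w(Y)\le Cmt$.
Denote by $a(g,s)$ and $b_i(g,s)$ the lifts of $a^{(s)}$ and
$b_i^{(s)}$ starting at $(g,s)$.

\medskip
\emph{The presentation.}
As letters, we take the edges of level $0$, the edges $a(g,t)$, and the
$m$ lifts of $e_0\cdots e_{t-1}$, which we call vertical paths. The
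edges have distinct ends by the choice of $Q$. The vertical paths are
shortest because an edge changes the level by at most one.

Collapsing the $2$-cells from the top down deforms $Y$ onto the union
of level $0$ and the vertical paths, and fixes all the vertices. So
$\pi_1(Y_*)$ is free on the edges of level $0$ and the vertical paths.
Take the vertical paths and the edges $b_i(g,0)$ as relators. The
resulting group is free on the $a(g,0)$. View the edges of every level
as elements of this group, by joining their ends vertically to level
$0$. Then
\[
b_i(g,s)=1\qquad\text{and}\qquad
a(g,s+1)=\prod_{i=1}^d a(gu_{s,i},s).
\]
Hence the matrix of exponent sums of the $a(g,t)$ is
$M=A_{t-1}\cdots A_0$, where the $(g,h)$ entry of $A_s$ is the number
of indices $i$ with $h=gu_{s,i}$. All row and column sums of $M$ are
equal to $d^t\le m$.

\medskip
\emph{The determinant.}
The matrix $A_s$ is the biadjacency matrix of a $d$-regular bipartite
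graph. A cycle in this graph spells a reduced word
$u_{s,i_1}u_{s,i_2}^{-1}u_{s,i_3}\cdots$ which is trivial in $Q$. So
the girth exceeds $4L$. Let $A_s'$ be the matrix given by
Lemma~\ref{lem:spectral}, and let $M'=A'_{t-1}\cdots A'_0$. Then
\[
|\det M'|\ge2^{mt},\qquad \|M'\|\le d^t<2^{14t},\qquad
\rho:=\rank(M-M')\le\frac{8mt}{L}\le\frac m{30}.
\]
Set $k=m-\rho$. By the min-max principle, the $i$-th largest singular
value of $M$ is at least the $(i+\rho)$-th largest singular value of
$M'$. So the product of the $k$ largest singular values of $M$ is at
least
\[
|\det M'|\,\|M'\|^{-\rho}\ge2^{mt/2}.
\]
By the Cauchy--Binet formula, the squares of the $k\times k$ minors of
$M$ add up to the $k$-th elementary symmetric function of the squared
singular values, which is at least $2^{mt}$. There are at most $4^m$
such minors. Hence $M$ has a $k\times k$ submatrix $B$ with
\[
|\det B|\ge2^{mt/2-m}\ge2^{mt/4}\ge e^{cmL}.
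\]
Take as inputs the $a(g,0)$ indexed by the columns of $B$, and add the
other $a(g,0)$ to the relators. Take as outputs the $a(g,t)$ indexed by
the rows of $B$. We have $|\mathcal R|\le(d+2)m$, so the cost is at
most $CmL$.
\end{proof}

\section{Large integers and commutators}\label{sec:integers}

We now realize an arbitrary integer at a bounded cost per binary digit.

\begin{proposition}\label{prop:integer}
Let $L\ge1000$ and $n\ge1$. The group $\Z$ has an $L$-presentation of
cost at most $C\log n+e^{CL}$ in which $1$ and $n$ are represented by
letters.
\end{proposition}

\begin{proof}
Let $k,m,B$ be as in Proposition~\ref{prop:block}. Let $J\ge1$ be the
least integer such that
\begin{equation}\label{eq:J}
|\det B|^J\ge n\,(4m^3J^2)^m,
\end{equation}
and set $S=(mJ)^2$. Since $\log|\det B|\ge cmL$ and $\log m\le CL$, we
have
\begin{equation}\label{eq:Jbound}
mLJ\le C(\log n+mL).
\end{equation}

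Take $J$ copies of the block, and add relators which identify the
outputs of each copy with the inputs of the next. Write $x_{0,i}$ for
the inputs of the first copy and $x_{j,i}$ for the outputs of the
$j$-th copy. The group presented is free on the $x_{0,i}$. After adding
their commutators, it becomes $\Z^k$, and $x_{j,i}$ becomes the $i$-th
row of $B^j$. From now on we use additive notation. Note that, by
repeated doubling, a multiple $hx$ of a letter can be represented by a
new generator using relators of total length at most $C\log(2+|h|)$.

Lemma~\ref{lem:sieve}, applied to $B^J$, gives an integer matrix $U$
with entries in $[0,S]$ and with zero last row, such that the first
$k-1$ rows of $B^J-U$ are part of a basis of $\Z^k$. Moreover, by
\eqref{eq:J}, we have $|\det(B^J-U)|\ge n$. Impose the relations
\[
x_{J,i}=\sum_lU_{il}\,x_{0,l}\qquad(1\le i<k).
\]
This takes relators of total length at most $Cm^2\log S$. The group is
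now $\Z$, and $x_{J,k}$ represents $\pm\det(B^J-U)$.

\medskip
Let $E\simeq\Z^{k(J+1)}$ be the free abelian group on the symbols
$x_{j,i}$, and let $\phi\colon E\to\Z$ be the natural surjection.
Consider the elements
\[
f_{j,i}=x_{j+1,i}-\sum_lB_{il}\,x_{j,l}\quad(0\le j<J),\qquad
f_{J,i}=x_{J,i}-\sum_lU_{il}\,x_{0,l}
\]
of $E$. They form a basis of $E\otimes\R$ because $\det(B^J-U)\ne0$.
The map $\phi$ vanishes on all of them except $f_{J,k}=x_{J,k}$, and
$|\phi(f_{J,k})|\ge n$.

Let $\nu\in\{1,n\}$ and choose $v\in E$ with $\phi(v)=\nu$. The
coordinate of $v$ along $f_{J,k}$ lies in $[-1,1]$. By subtracting
integer multiples of the other $f_{j,i}$, we can bring the other
coordinates into $[0,1)$ without changing $\phi(v)$. The integer
coefficients of $v=\sum v_{j,l}\,x_{j,l}$ then satisfy
\begin{equation}\label{eq:digits}
|v_{j,l}|\le m+1\quad(j\ge1),\qquad |v_{0,l}|\le m+mS .
\end{equation}

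The terms with $j=0$ can be represented using relators of total length
at most $Cm\log S$. For the others, we group equal digits as in Yao's
method for addition chains \cite{Yao}. Set $z_{m+2}=0$ and introduce
new generators
\[
z_h=z_{h+1}+\sum_{j\ge1,\ |v_{j,l}|=h}
\operatorname{sign}(v_{j,l})\,x_{j,l}\qquad(1\le h\le m+1).
\]
These relators have total length at most $kJ+2(m+1)$, and
\[
z_1+\dots+z_{m+1}=\sum_{j\ge1}\sum_l v_{j,l}\,x_{j,l}.
\]
One more generator, with a relator of length at most $Cm$, now
represents $\nu$. We do this for both values of $\nu$.

The relators added to the $J$ blocks have total length at most
$C(mJ+m^2\log S)$. This is at most $C(mJ+m^3)$, because
$\log J\le\log m+J/m$. The cost is therefore at most $C(mLJ+m^3L)$, and
we conclude by \eqref{eq:Jbound}.
\end{proof}

Commutation relations can be imposed in bulk by a product of graphs.

\begin{proposition}\label{prop:product}
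For all $L,r\ge1$, the product $F_r\times F_r$ of two free groups of
rank $r$ has an $L$-presentation of cost at most $Cr^2+e^{CL}$ in which
the $2r$ standard generators are represented by letters.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:quotient} provides a connected $4$-regular Cayley graph
of girth at least $2L$ with $m\le e^{CL}$ vertices. Let $\Gamma$ be a
connected cover of it with $\lceil r/m\rceil$ sheets. Then $\Gamma$ has
at most $r+m$ vertices and $b_1(\Gamma)>r$. The square complex
$Y=\Gamma\times\Gamma$ is $2L$-large and has weight at most
$C(r+m)^2$.

Take as letters the edges of $\Gamma\vee\Gamma\subset Y$. Killing the
edges of a spanning tree of $\Gamma\vee\Gamma$ gives the group
$\pi_1(\Gamma)\times\pi_1(\Gamma)$, and the remaining letters form
bases of the two factors. Kill all but $r$ letters in each basis. The
relators have total length at most $4(r+m)$.
\end{proof}

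\section{Two lower bounds}\label{sec:lower}

In this section, $G$ is a nontrivial group of zero Grushko free index.
We use the following consequence of \cite[Theorem~3.5 and
Lemma~4.2]{RS}. We have $\sigma(G)\ge\frac14$, and there is a piecewise
flat $2$-complex $X$ with
\[
\pi_1(X)\simeq G,\qquad\sys(X)=1,\qquad V:=\area(X)\le2\sigma(G),
\]
in which every ball of radius $\frac1{200}$ has area at least
$400^{-2}$. We fix such a complex and set
$L=\lceil\log(10+\sigma(G))\rceil$.

\begin{theorem}\label{theo:lower}
With this notation,
\begin{enumerate}
\item[(i)] for every prime $p$,
\[
\dim H_2(G;\F_p)+\log|\Tors H_1(G;\Z)|\le C\sigma(G)L^2;
\]
\item[(ii)] for every subgroup $H\subset G$ of finite index $\nu$,
\[
\left|\,b_1(G)-1-\frac{b_1(H)-1}{\nu}\,\right|
\le C\,\frac{\sigma(G)L^2}{\log L}.
\]
\end{enumerate}
\end{theorem}

As in \cite{RS,BBB}, we replace $X$ by a nerve. We construct it from
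the randomly shifted Voronoi cells of G.~Miller, R.~Peng and S.~C.~Xu
\cite{MPX}.

For small $\eta>0$, subdivide $X$ into at most $CV/\eta^2$ triangles,
with all edges of length at most $\eta$. To do so, cut each face along
a square grid of mesh $\eta/2$, subdivide the edges of $X$ compatibly,
and cone each convex piece from an interior point. The pieces which
meet the edges of $X$ give only $O(1/\eta)$ triangles as $\eta\to0$. We
fix such a subdivision with $\eta\le\frac1{100L}$.

Given a coloring of the vertices, we say that a triangle is of
\emph{type $j$} if its vertices have exactly $j$ colors.

\begin{lemma}\label{lem:color}
There is a coloring of the vertices whose color classes have diameter
at most $\frac2{25}$, with at most $CVL/\eta$ triangles of type $2$ and
at most $CVL^2$ triangles of type $3$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_n$ be a maximal $\frac1{50}$-separated set in $X$. The
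bound on the area of balls gives $n\le CV$. Let $\delta_1,\dots,\delta_n$
be independent exponential random variables with rate
$\beta=50\log(10n)\le CL$. Give a vertex $x$ the color $i$ for which
the score $\delta_i-\dist(x,p_i)$ is largest. With probability at least
$\frac9{10}$, all the $\delta_i$ are at most $\frac1{50}$. In this
case, every vertex of color $i$ is within distance $\frac1{25}$ of
$p_i$.

If a triangle is of type $j+1$, then at any given one of its vertices
the $j+1$ largest scores differ by at most $2\eta$. Condition on the
set of indices of the $j$ largest scores and on the values of all the
other scores, the largest of which we call $\tau$. The $j$ remaining
scores are then independent, and each is conditioned to exceed $\tau$.
Since the exponential law is memoryless, each is at most $\tau+2\eta$
with probability at most $2\beta\eta$. So a triangle is of type $j+1$
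with probability at most $(2\beta\eta)^j$. The lemma follows from
Markov's inequality.
\end{proof}

Fix such a coloring. A \emph{region} is a component of the graph formed
of all the vertices and the monochromatic edges. Consider also the
graph whose vertices are the midpoints of the other edges, and which
has one segment in each triangle of type $2$. Its components will be
called \emph{walls}. The total length of the walls is at most $CVL$.
All the edges which meet a given wall join the same two regions.

Let $K$ be the complex with one vertex for each region, one edge for
each wall, and one triangle for each triangle of type $3$. There is a
natural map $f\colon X\to K$, affine on each simplex. It sends each
wall to the midpoint of the corresponding edge.

\begin{lemma}\label{lem:nerve}
The map $f$ induces an isomorphism of fundamental groups.
\end{lemma}

\begin{proof}
Since the regions are connected, every edge path of $K$ is the image of
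a path of $X$. So $f_*$ is onto.

Define $g\colon K\to X$ by sending each vertex to a point of its
region, and each edge to a minimizing segment. These segments have
length at most $\frac4{25}+\eta$. Hence the boundary of each triangle
goes to a loop of length less than one, and $g$ extends to $K$. Join
each vertex $x$ of $X$ to $gf(x)$ by a minimizing segment. For each
edge $e$ of $X$, the loop formed of $e$, $gf(e)$ and the two segments
at the ends of $e$ has length at most $\frac8{25}+2\eta<1$. So $gf$ is
homotopic to the inclusion on the $1$-skeleton, and $f_*$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lower}]
Let $s\le CVL^2$ be the number of triangles of $K$. The map
$H_2(K;\F_p)\to H_2(G;\F_p)$ is onto, so $\dim H_2(G;\F_p)\le s$. The
order of $\Tors H_1(K;\Z)$ divides each nonzero minor of maximal size
of the boundary matrix $\partial_2$. By Hadamard's inequality, it is at
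most $3^{s/2}$, as in \cite{BBB}. This proves (i).

\medskip
For (ii), we describe the cocycles of $K$ by a linear system which is
local in $X$, and apply an argument of W.~L\"uck \cite{Lu}.

A \emph{site} is a pair formed of a triangle of type $3$ and the
midpoint of one of its sides. In each wall $\omega$ which carries a
site, choose a walk of length at most $2\length(\omega)$ through all
the vertices. Mark a sequence of points along this walk, so that
consecutive marks bound arcs of length at most $1/L$ and each site of
$\omega$ has its own mark, placed at its midpoint. Distinct marks may
occupy the same point. We can do this with a total of $n\le CVL^2$
marks.

Assign a real unknown to each mark. Require consecutive unknowns in a
wall to be equal. For each triangle of type $3$, require the unknowns
of its three sites to satisfy the cocycle equation, with signs given by
a fixed orientation of the edges of $K$. The matrix $\Phi$ of this
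system has entries $0,\pm1$, with at most three nonzero entries in each
row and each column. Its kernel is the space of $1$-cocycles of $K$
which vanish on the edges lying in no triangle. If $K$ has $v$ vertices
and $e$ such edges, then
\[
\dim\ker\Phi=b_1(G)-1+v-e .
\]
Lift the whole construction to the $\nu$-sheeted covers of $X$ and $K$
defined by $H$. We obtain a matrix $\Phi'$ of the same kind, with
$\nu n$ columns, and
\[
\dim\ker\Phi'=b_1(H)-1+\nu(v-e).
\]

Set $\Delta=\Phi^*\Phi$ and $\Delta'=\Phi'^*\Phi'$. Their spectra lie
in $[0,9]$. The trace of $\Delta^j$ is a signed count of closed
sequences of $j$ steps, where a step goes from an unknown to an unknown
through an equation containing both. Each step determines a path in $X$
of length at most $1/L$, namely an arc of a walk, a segment in a
triangle, or a constant path. If $j<L$, the resulting loop is
contractible, so its $\nu$ lifts are closed. Therefore
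\begin{equation}\label{eq:traces}
\tr\Delta'^j=\nu\tr\Delta^j\qquad(0\le j<L).
\end{equation}

The product of the nonzero eigenvalues of $\Delta$ is a positive
integer. Hence, for $0<\tau<1$, at most $n\log9/\log(1/\tau)$ of them
are below $\tau$. Taking $\tau=L^{-1/2}$, we get
\[
0\le\tr\bigl(I-\tfrac19\Delta\bigr)^{L-1}-\dim\ker\Phi
\le n\left(\frac{\log9}{\log(1/\tau)}+e^{-\tau(L-1)/9}\right)
\le\frac{Cn}{\log L}.
\]
The same holds for $\Delta'$, with $\nu n$ in place of $n$. By
\eqref{eq:traces}, the numbers $\dim\ker\Phi$ and
$\frac1\nu\dim\ker\Phi'$ differ by at most $Cn/\log L$. This
proves~(ii).
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{theo:abelian}]
Write $A=A_1\times\dots\times A_r$ with $A_i$ cyclic, following the
invariant factor decomposition. There is a prime $p$ such that
$A_i/pA_i\ne0$ for all $i$. By the K\"unneth formula,
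$\dim H_2(A;\F_p)\ge r(r-1)/2$. The group $A$ has zero Grushko free
index, so Theorem~\ref{theo:lower}(i) gives
\[
N\le C\sigma(A)\log^2(10+\sigma(A)).
\]
As $N\ge1+\log2$, it follows that $\sigma(A)\ge cN/(\log N)^2$.

For the upper bound we may assume that $N$ is large, since a bound on
$N$ leaves finitely many groups. Let $L\ge1000$. If
$A_i\simeq\Z/n_i\Z$, take the presentation of
Proposition~\ref{prop:integer} and kill the letter which represents
$n_i$. If $A_i\simeq\Z$, take a single edge. In both cases, some letter
$z_i$ generates $A_i$.

Form the disjoint union of these presentations and of the presentation
of $F_r\times F_r$ from Proposition~\ref{prop:product}. Identify $z_i$
with the $i$-th generator of each of the two factors. The group
presented is the quotient of $A_1*\dots*A_r$ by the commutators
$[z_i,z_j]$, that is, $A$. The cost is at most
\[
C\log|\Tors A|+Cr^2+re^{CL}\le CN+\sqrt N\,e^{CL}.
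\]
By Theorem~\ref{theo:cost}, we get
$\sigma(A)\le C(N+\sqrt N\,e^{CL})/L^2$. It remains to take
$L=\lfloor c\log N\rfloor$, with $c$ so small that $e^{CL}\le\sqrt N$.
\end{proof}

\begin{example}
For $n\ge3$, the Baumslag--Solitar group and the Heisenberg lattice
\[
\langle x,z\mid xzx^{-1}=z^n\rangle,\qquad
\langle x,y,z\mid[x,y]=z^n,\ [x,z]=[y,z]=1\rangle
\]
also have systolic area $\asymp\log n/(\log\log n)^2$. Indeed, they are
obtained from the presentation of Proposition~\ref{prop:integer} by
adding boundedly many generators and short relators. The lower bound
follows from Theorem~\ref{theo:lower}(i), since the torsion subgroups
of their abelianizations have orders $n-1$ and $n$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{theo:universal}]
Suppose that $G$ has an ordinary presentation whose relators have total
length at most $M$, where $M\ge2$. For every $L$, this is an
$L$-presentation of cost at most $LM$. Theorem~\ref{theo:cost}, with
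$L=\lceil c\log M\rceil$ and $c$ small, yields
\begin{equation}\label{eq:length}
\sigma(G)\le C\,\frac M{\log M}.
\end{equation}
Collapsing a maximal tree in a complex with $\kappa(G)$ triangles shows
that we can take $M=3\kappa(G)$. Finally, $\kappa(G)\ge2$ since $G$ is
unfree.
\end{proof}

\begin{remark}
If $H$ has index $\nu\ge2$ in $G$, then $\kappa(H)\le\nu\kappa(G)$.
Hence $\sigma(H)\le C\kappa(G)\,\nu/\log\nu$. Thus the systolic area is
sublinear in the index along every sequence of subgroups of every
group.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{theo:free}]
The upper bound follows from \eqref{eq:length} with $M=3k\kappa(G)$.

We prove the lower bound for every group $G$ of zero Grushko free index
which has a subgroup $H$ of finite index $\nu$ such that
\[
\delta:=b_1(G)-1-\frac{b_1(H)-1}\nu\ne0 .
\]
If $G$ is finite, we take $H=1$. If $G$ is a surface group, we take the
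group of a connected orientable double cover, and $|\delta|=\frac12$.

Let $\widehat X\to X$ be a cover which realizes $H\subset G$. Glue $k$
copies of $\widehat X$ along the fiber over the base point. The result
is a connected $\nu$-sheeted cover of the wedge of $k$ copies of $X$.
Its fundamental group $H_k\subset G^{*k}$ satisfies
$b_1(H_k)=kb_1(H)+(k-1)(\nu-1)$. Hence
\[
b_1(G^{*k})-1-\frac{b_1(H_k)-1}\nu=k\delta .
\]
By the uniqueness of the Grushko decomposition, $G^{*k}$ has zero
Grushko free index. Theorem~\ref{theo:lower}(ii) shows that
$\sigma_k=\sigma(G^{*k})$ satisfies
\[
k|\delta|\le C\,\frac{\sigma_k\log^2(10+\sigma_k)}
{\log\log(10+\sigma_k)} .
\]
If $\sigma_k\le k$, the right-hand side is at most
$C\sigma_k(\log k)^2/\log\log k$, and the lower bound follows. If
$\sigma_k>k$, it is obvious.
\end{proof}

\begin{question}
Is $\sigma\bigl((\Z/2\Z)^{*k}\bigr)\asymp k/\log k$? A positive answer
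would show that Theorem~\ref{theo:universal} is optimal.
\end{question}

\appendix
\section{Two lemmas on matrices}

The first lemma relies on the classical relation between Chebyshev
polynomials and nonbacktracking paths. See \cite{So} for its use in
counting eigenvalues.

\begin{lemma}\label{lem:spectral}
Let $q=10^4$ and $d=q+1$. Let $A$ be the $m\times m$ biadjacency matrix
of a $d$-regular bipartite graph of girth greater than $4L$. There is a
real matrix $A'$ with
\[
\rank(A-A')\le\frac{8m}L,\qquad\|A'\|\le d,\qquad|\det A'|\ge2^m .
\]
\end{lemma}

\begin{proof}
Let $s_1\le\dots\le s_m=d$ be the singular values of $A$. The adjacency
matrix $H$ of the graph has eigenvalues $\pm s_j$. Let $D_i$ be the
matrix which counts the nonbacktracking paths of length $i$. Then
$HD_1=D_2+dD_0$, and $HD_i=D_{i+1}+qD_{i-1}$ for $i\ge2$. Define
polynomials by $P_0=1$, $P_1=x$ and $P_{i+1}=xP_i-qP_{i-1}$. By
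induction, $P_i(H)=D_i+D_{i-2}+D_{i-4}+\cdots$. The $P_i$ are rescaled
Chebyshev polynomials of the second kind, and
\[
P_{2j}(2\sqrt q\sin\theta)=(-q)^j\,\frac{\cos(2j+1)\theta}{\cos\theta}.
\]

Fix an integer $\ell$ with $1\le\ell\le L$, and set
$f=\sum_{j=0}^{\ell-1}(-q)^{-j}P_{2j}$. If $|x|\le\sqrt q/(2\ell)$,
then $x=2\sqrt q\sin\theta$ with $|\theta|\le1/(2\ell)$. Therefore
$f(x)\ge\ell\cos1\ge\ell/2$.

On the other hand, $f(H)=\sum_{i<\ell}\alpha_iD_{2i}$, where
$\alpha_i=\sum_{j=i}^{\ell-1}(-q)^{-j}$ satisfies
$|\alpha_i|\le q^{-i}$. By the assumption on the girth, each row of
$D_{2i}$ is the indicator function of a sphere of radius $2i$, which
has at most $2q^{2i}$ points. So each row of $f(H)$ has squared norm at
most $2\ell$, and $\tr f(H)^2\le4m\ell$. Comparing the two estimates,
we obtain
\begin{equation}\label{eq:count}
\#\Bigl\{j\Bigm| s_j\le\frac{\sqrt q}{2\ell}\Bigr\}\le\frac{8m}\ell .
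\end{equation}

If $8m/L<j\le m$, take $\ell=\lfloor8m/j\rfloor+1$. Then $\ell\le L$,
$8m/\ell<j$ and $\ell\le9m/j$. So \eqref{eq:count} gives
$s_j>100j/(18m)$. Define $A'$ by replacing each $s_j$ by
$\max\{s_j,100j/(18m)\}$ in a singular value decomposition of $A$. At
most $8m/L$ values change, none exceeds $d$, and
\[
|\det A'|\ge\Bigl(\frac{100}{18}\Bigr)^m\frac{m!}{m^m}
\ge\Bigl(\frac{100}{18e}\Bigr)^m\ge2^m .\qedhere
\]
\end{proof}

The second lemma is a sieve. The treatment of the large primes follows
an idea of T.~Ekedahl \cite{Ek}.

\begin{lemma}\label{lem:sieve}
Let $2\le k\le m$, $m\ge10^4$, $J\ge1$ and $S=(mJ)^2$. Let $M$ be a
nonsingular integer $k\times k$ matrix whose entries have absolute
value at most $m^J$. There is an integer matrix $U$, with entries in
$[0,S]$ and with zero last row, such that the first $k-1$ rows of $M-U$
are part of a basis of $\Z^k$ and
\[
|\det(M-U)|\ge(4mS)^{-m}\,|\det M| .
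\]
\end{lemma}

\begin{proof}
Integer vectors are part of a basis if and only if they are linearly
independent modulo every prime. We modify the rows in turn. Let
$i\le k-1$ and suppose that the modified rows $r_1,\dots,r_{i-1}$ are
independent modulo every prime. Replace the $i$-th row $y$ by $y-u$,
where $u$ is uniformly distributed in $\{1,\dots,S\}^k$. All the minors
which occur are bounded by $(k(m^J+S))^k\le m^{5mJ}$. So a nonzero
minor has at most $\omega=5mJ\log_2m$ prime factors.

Call a prime $p$ \emph{bad} if $y-u$ lies in the span of
$r_1,\dots,r_{i-1}$ modulo $p$. This span has codimension at least two.
Hence $p$ is bad with probability at most $(1/p+1/S)^2$, which is less
than $1/S$ if $p>S$. Since $\sum_pp^{-2}<0.46$, the probability that
some prime $p\le S$ is bad is at most $0.46+(2\log S+1)/S$.

Consider now the primes $p>S$. After permuting the columns, we may
assume that the minor $\delta$ of $r_1,\dots,r_{i-1}$ on the first
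$i-1$ columns is nonzero; if $i=1$, set $\delta=1$. The probability
that some prime $p>S$ dividing $\delta$ is bad is at most $\omega/S$.
Let $\delta'$ and $\delta''$ be the minors of $r_1,\dots,r_{i-1},y-u$
on the columns $1,\dots,i-1,i$ and $1,\dots,i-1,i+1$. A bad prime
divides both. The minor $\delta'$ depends only on $u_1,\dots,u_i$, and
it is affine in $u_i$ with slope $-\delta$. So it vanishes with
probability at most $1/S$. Fix $u_1,\dots,u_i$ such that
$\delta'\ne0$. The minor $\delta''$ is affine in $u_{i+1}$ with slope
$-\delta$. So each prime factor $p>S$ of $\delta'$ which does not
divide $\delta$ divides $\delta''$ with probability at most $1/S$. In
all, some prime $p>S$ is bad with probability at most $(2\omega+1)/S$.

Finally, let $D\ne0$ be the determinant before this step. The new
determinant is $D-\sum_lu_lc_l$, where the $c_l$ are cofactors. If
$|c_l|\le|D|/(2kS)$ for all $l$, its absolute value is at least
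$|D|/2$. Otherwise, take $l$ with $|c_l|>|D|/(2kS)$. Given the other
coordinates of $u$, at most one value of $u_l$ makes the absolute value
smaller than $|c_l|/2$. In both cases, it is at least $|D|/(4mS)$ with
probability at least $1-1/S$.

The total probability of failure is at most
$0.46+(2\log S+2\omega+3)/S<1$. So a suitable $u$ exists, and the lemma
follows after $k-1$ steps.
\end{proof}

\end{document}
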